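\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title[The Lane--Emden system in exterior and punctured domains]{Asymptotic classification and Liouville theorems for the Lane--Emden system in exterior and punctured domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the behaviour at infinity, and at an isolated singularity, of all positive solutions of the Lane--Emden system
\[
-\Delta u=v^{p},\qquad -\Delta v=u^{q}
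\]
in dimensions $n\geq3$, for all exponents above the Serrin curve and on or below the critical hyperbola. A solution either is regular, or is asymptotic to the explicit homogeneous solution (subcritical case) or to a periodic radial solution of Fowler type (critical case). This extends the theorems of Gidas--Spruck and Caffarelli--Gidas--Spruck to the system. We also classify the singular solutions in $\R^n\setminus\{0\}$. As a consequence, the Dirichlet problem outside a star-shaped obstacle has no positive solution on or below the critical hyperbola, and for a ball this range is optimal. No growth, symmetry or integrability of the solutions is assumed.
\end{abstract}
\maketitle
{\small {\bf Keywords:} Lane--Emden system, exterior domains, isolated singularities, critical hyperbola, Fowler solutions, Liouville theorems.}

\section{Introduction}

This paper is about positive classical solutions of the Lane--Emden system
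\begin{equation}\label{LE}
-\Delta u=v^{p},\qquad -\Delta v=u^{q}
\end{equation}
in an exterior domain or a punctured ball of $\R^n$. Throughout, $n\geq3$ and, without loss of generality, $0<p\leq q$. The pair $(p,q)$ is called subcritical, critical or supercritical according as
\begin{equation}\label{hyp}
\frac1{p+1}+\frac1{q+1}-\frac{n-2}{n}
\end{equation}
is positive, zero or negative. For $pq>1$ put
\[
\alpha:=\frac{2(p+1)}{pq-1},\qquad \beta:=\frac{2(q+1)}{pq-1},\qquad \kappa:=\alpha+\beta-(n-2).
\]
Then $\alpha\leq\beta$, the number $\kappa$ has the sign of \eqref{hyp}, and \eqref{LE} is invariant under the dilations $u_\lambda(x):=\lambda^\alpha u(\lambda x)$, $v_\lambda(x):=\lambda^\beta v(\lambda x)$. Our assumption on the exponents is
\begin{equation}\tag{$\mathbf H$}\label{H}
pq>1,\qquad \beta<n-2,\qquad \kappa\geq0 .
\end{equation}
The curve $\beta=n-2$ is the Serrin curve. If one of the first two conditions fails, then \eqref{LE} has no positive supersolution in any exterior domain (see \cite{AS}). Under \eqref{H} there is an explicit solution $u_*:=U_*|x|^{-\alpha}$, $v_*:=V_*|x|^{-\beta}$, where $U_*,V_*>0$ are determined by
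\[
aU_*=V_*^p,\quad bV_*=U_*^q,\qquad a:=\alpha(n-2-\alpha),\quad b:=\beta(n-2-\beta).
\]

\begin{defn}
A solution has \emph{fast decay} if $|x|^{n-2}v(x)$ and $u(x)/\omega(|x|)$ have finite positive limits as $|x|\to\infty$. Here $\omega(r)$ is $r^{2-n}$, $r^{2-n}\log r$ or $r^{2-(n-2)p}$ according as $p$ is greater than, equal to or less than $\frac n{n-2}$.

In the critical case, a \emph{Fowler solution} is a positive radial solution in $\R^n\setminus\{0\}$ for which $(r^\alpha u,r^\beta v)$ is a periodic, possibly constant, function of $\log r$.
\end{defn}

\begin{defn}
Let $(\alpha',\beta'):=\frac{n-2}{\alpha+\beta}(\alpha,\beta)$. The \emph{Pohozaev integral} of a solution is $P(r):=\int_{\partial B_r}J\cdot\nu$, where
\[
J:=(x\cdot\nabla u+\alpha'u)\nabla v+(x\cdot\nabla v+\beta'v)\nabla u-x\Big(\nabla u\cdot\nabla v-\frac{u^{q+1}}{q+1}-\frac{v^{p+1}}{p+1}\Big).
\]
\end{defn}

Differentiation gives the Rellich--Pohozaev identity (see \cite{M})
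\begin{equation}\label{div}
\operatorname{div}J=\frac{2\kappa}{(\alpha+\beta)(\alpha+\beta+2)}\,\big(\alpha u^{q+1}+\beta v^{p+1}\big).
\end{equation}
In the critical case $P$ is therefore independent of $r$. It is then also invariant under dilations.

For the scalar equation $-\Delta u=u^p$, the behaviour of positive solutions at a singular point and at infinity was found by Gidas and Spruck \cite{GS} for $\frac n{n-2}<p<\frac{n+2}{n-2}$, and by Caffarelli, Gidas and Spruck \cite{CGS} for $p=\frac{n+2}{n-2}$; see \cite{KMPS} for rates of convergence. For the biharmonic equation, which is the case $p=1$ of \eqref{LE}, we refer to \cite{FK,JX,Lin,Y}. Liouville theorems for exterior Dirichlet problems were obtained by Reichel and Zou \cite{RZ} with moving spheres. Dai and Qin \cite{DQ} used their method of scaling spheres to treat $(-\Delta)^su=f(x,u)$ outside a ball for general subcritical $f$, and raised the corresponding question for Navier problems; see \cite{GL} for the biharmonic case.

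These results rely on the Kelvin transform, on a monotone energy, or on integral identities special to the scalar equation. For \eqref{LE}, arguments by inversion require $q\leq\frac{n+2}{n-2}$, which on the critical hyperbola leaves only the point $p=q$. The natural energy is not monotone, even for radial solutions. Earlier work on the local behaviour of solutions of \eqref{LE} includes \cite{B} and, in the radial case, \cite{BG}. To our knowledge, a classification for general $(p,q)$ has not been available, either below or on the critical hyperbola.

The theory of \emph{entire} solutions was completed only recently. The Lane--Emden conjecture, previously known for $n\leq4$ (see \cite{PQS,S}), was proved in \cite{OAI}, and the critical case was classified by Guo, Hu, Peng and Yuan \cite{GHPY}. Related developments can be found in \cite{HLZ,LLW,MW}.

\begin{thmA}
{\rm(i) (\cite{OAI})} If $(p,q)$ is subcritical, then \eqref{LE} has no positive classical solution in $\R^n$.

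{\rm(ii) (\cite{GHPY})} If $(p,q)$ is critical, then every positive classical solution of \eqref{LE} in $\R^n$ is a \emph{bubble}, that is, a translate of a dilate of the radial ground state of Lions \cite{L}.
\end{thmA}

Both sources are preprints. We use Theorem A only for bounded solutions and only for the given pair $(p,q)$. Bubbles have fast decay, by a theorem of Hulshof and van der Vorst \cite{HV}.

Our main result is the following.

\begin{thm}\label{Thm1}
Assume \eqref{H}. Let $(u,v)$ be a positive solution of \eqref{LE} in $\{|x|>r\}$, respectively in $\{0<|x|<r\}$. As $|x|\to\infty$, respectively $x\to0$, exactly one of the following alternatives holds.
\begin{enumerate}
\item[(i)] $(u,v)$ has fast decay, respectively extends to a classical solution in $B_r$.
\item[(ii)] $u/u^0\to1$ and $v/v^0\to1$, where $(u^0,v^0)=(u_*,v_*)$ in the subcritical case, and $(u^0,v^0)$ is a Fowler solution in the critical case.
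\end{enumerate}
In the critical case, $P=0$ in {\rm(i)} and $P<0$ in {\rm(ii)}. If $(u^0,v^0)\neq(u_*,v_*)$, then the errors in {\rm(ii)} are $O(\min\{|x|,|x|^{-1}\}^{\delta})$ for some $\delta>0$.
\end{thm}

The global singular solutions are described by the next theorem.

\begin{thm}\label{Thm2}
Assume \eqref{H}. Every positive solution of \eqref{LE} in $\R^n\setminus\{0\}$ with a non-removable singularity at $0$ is radial.
\begin{enumerate}
\item[(i)] In the subcritical case, either it equals $(u_*,v_*)$, or it is asymptotic to $(u_*,v_*)$ at $0$ and has fast decay.
\item[(ii)] In the critical case it is a Fowler solution. The Pohozaev integral is a bijection from the Fowler solutions modulo dilations onto $[P_*,0)$, where $P_*$ is its value for $(u_*,v_*)$.
\end{enumerate}
\end{thm}

We apply Theorem \ref{Thm1} to the exterior Dirichlet problem
\begin{equation}\label{Dir}
\begin{cases}
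-\Delta u=v^p,\quad-\Delta v=u^q,\quad u,v\geq0&\text{in }\Omega:=\R^n\setminus\overline{\mathcal O},\\
u=v=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
where $\mathcal O$ is a bounded $C^2$ domain and $u,v\in C^2(\Omega)\cap C(\overline\Omega)$. Nothing is prescribed at infinity.

\begin{thm}\label{Thm3}
Let $p,q>0$. If $\mathcal O$ is star-shaped and $(p,q)$ is subcritical or critical, then \eqref{Dir} has only the zero solution. If $\mathcal O$ is a ball, then \eqref{Dir} has a positive solution if and only if $(p,q)$ is supercritical.
\end{thm}

\begin{rem}
The main point of Theorem \ref{Thm3} is the critical case. There the energy may be infinite, and the Pohozaev flux at infinity need not vanish; Theorem \ref{Thm1} determines its sign. The subcritical case is a short consequence of Theorem A and the doubling argument of \cite{PQS}, and the existence statement is elementary. We do not treat weights or fractional orders.
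\end{rem}

The proof of Theorem \ref{Thm1} has three parts.

First we prove that $u\leq C|x|^{-\alpha}$ and $v\leq C|x|^{-\beta}$. In the critical case, bubbles could accumulate at the singular point or escape to infinity. We follow the tail of such a bubble until it has passed around the origin, and then change the centre of the Pohozaev integral. The use of a first contact radius and of the sign of a regular part comes from the blow-up analysis of Schoen and Li (see \cite{Li}, and \cite{DFGQ} for a recent use without conformal invariance).

Next we show that limits of dilations are radial. We cut the level sets of $u^q$ and $v^p$ into intervals and balance the forces between them. The attraction of intervals underlies continuous Steiner symmetrization \cite{Br,CHVY}, and was brought to the Lane--Emden system in \cite{OAI}. By selecting only intervals whose midpoints lie beyond a fixed plane, we avoid the infinite energy at the origin.

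Finally we study the radial system, which has four dimensions. Its bounded orbits are ordered, in the spirit of van den Berg's work on fourth order equations \cite{vdB} (see also \cite{FK}). From this ordering we construct a strict Lyapunov function below the hyperbola, and obtain periodicity and the sign of $P$ on it.

The letters $C$ and $c$ stand for positive constants which may change from one occurrence to the next. We write $\Gamma$ for the fundamental solution of $-\Delta$.

\section{Proof of Theorem \ref{Thm1}}

We assume \eqref{H} in this section. Put $\mu:=\min\{n-2,(n-2)p-2\}$. Then
\begin{equation}\label{exps}
p\beta=\alpha+2,\qquad q\alpha=\beta+2,\qquad \mu>\alpha,\qquad q\mu>n .
\end{equation}
Indeed, $\beta<n-2$ is equivalent to $q((n-2)p-2)>n$, and together with $p\leq q$ it implies $q(n-2)>n$.

Let $\cE$ be one of the two \emph{ends} $\cE_0:=\{0<|x|\leq1\}$ and $\cE_\infty:=\{|x|\geq1\}$. After a dilation, the solution in Theorem \ref{Thm1} is defined in $\{0<|x|<4\}$ or in $\{|x|>\frac14\}$; we then call it a \emph{solution on} $\cE$. ``At the end'' means as $|x|\to0$ for $\cE_0$, and as $|x|\to\infty$ for $\cE_\infty$. By superharmonicity,
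\begin{equation}\label{low}
v\geq c\ \text{ on }\cE_0,\qquad v\geq c|x|^{2-n}\ \text{ on }\cE_\infty,
\end{equation}
and likewise for $u$. We use the notation
\[
M:=u^{1/\alpha}+v^{1/\beta},\qquad N(r):=\max_{|x|=r}|x|M(x),
\]
and write $M_j$ for the function associated with $(u_j,v_j)$.

\subsection{Preliminary estimates}

\begin{lem}\label{grad}
If $(u,v)$ is a positive solution in $B_\rho(x)$ with $M\leq L/\rho$, then at the point $x$
\[
\rho|\nabla u|+\rho^2v^p\leq C(L)u,\qquad \rho|\nabla v|+\rho^2u^q\leq C(L)v .
\]
\end{lem}

\begin{proof}
Shrinking the ball and rescaling, we may assume that the ball is $B_1$ and that $M$ is as small as we wish. Let $i_1,i_2$ be the infima of $u,v$ over $B_{1/2}$. The weak Harnack inequality gives $\int_{B_{3/4}}u\leq Ci_1$ and $\int_{B_{3/4}}v\leq Ci_2$. Green's function of $B_1$ gives $i_2^p\leq Ci_1$ and $i_1^q\leq Ci_2$.

Let $X(r),Y(r)$ be the suprema of $u,v$ over $B_r$. For $\frac12\leq r<s\leq\frac34$, the mean value formula yields
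\[
X(r)\leq C(s-r)^{-n}i_1+CY(s)^p,\qquad Y(r)\leq C(s-r)^{-n}i_2+CX(s)^q .
\]
Combining these through an intermediate radius, we find $k>0$ such that
\[
Y(r)\leq C(s-r)^{-k}i_2+CY(s)^{pq}\leq C(s-r)^{-k}i_2+\tfrac12Y(s),
\]
because $pq>1$ and $Y$ is small. The standard iteration lemma gives $Y(\frac12)\leq Ci_2$. In the same way $X(\frac12)\leq Ci_1$. The interior gradient estimate now finishes the proof.
\end{proof}

If $N\leq L$ on $[r/2,2r]$, then Lemma \ref{grad} gives
\begin{equation}\label{Pbound}
|P(r)|\leq C(L)\,r^{-\kappa}N(r)^{\alpha+\beta}.
\end{equation}

\begin{lem}\label{small}
There is $\varepsilon_0=\varepsilon_0(n,p,q)>0$ such that alternative {\rm(i)} of Theorem \ref{Thm1} holds for every solution on $\cE$ which satisfies $|x|M\leq\varepsilon_0$ on $\cE$.
\end{lem}

\begin{proof}
Fix $\gamma=\frac12$ for $\cE_0$, and $\gamma\in(1,\frac{n-2}\beta)$ for $\cE_\infty$. For $\varepsilon>0$ the number $S:=\sup_{\cE}M/(\varepsilon|x|^{-1}+|x|^{-\gamma})$ is finite, and
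\[
v^p\leq M^{\alpha+2}\leq C\varepsilon_0^2S^\alpha\big(\varepsilon^\alpha|x|^{-\alpha-2}+|x|^{-\gamma\alpha-2}\big).
\]
The maximum principle applies to $u$ on $\cE$, since $u=O(|x|^{-\alpha})$ with $0<\alpha<n-2$. As $-\Delta|x|^{-\sigma}=\sigma(n-2-\sigma)|x|^{-\sigma-2}$, we get
\[
u\leq\varepsilon_0^\alpha|x|^{-\gamma\alpha}+C\varepsilon_0^2S^\alpha\big(\varepsilon^\alpha|x|^{-\alpha}+|x|^{-\gamma\alpha}\big).
\]
The same holds for $v$ with $\beta$ in place of $\alpha$. Hence $S\leq C\varepsilon_0+C(\varepsilon_0^{2/\alpha}+\varepsilon_0^{2/\beta})S$. For small $\varepsilon_0$ this bounds $S$ independently of $\varepsilon$, so $M\leq C|x|^{-\gamma}$.

On $\cE_0$, the same comparison improves a bound $M\leq C|x|^{-\gamma}$, $0<\gamma<1$, to any exponent larger than $\max\{0,\gamma-2(1-\gamma)/\beta\}$. After finitely many steps $\gamma(\beta+2)<2$. Then $u$ and $v$ are bounded, and the singularity is removable.

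On $\cE_\infty$, suppose that $u\leq C|x|^{-\sigma}$ with $\alpha<\sigma\leq n/q$. Comparison gives $v\leq C|x|^{-\sigma_1}$ for all $\sigma_1<q\sigma-2$, and then $u\leq C|x|^{-\sigma_2}$ for all $\sigma_2<\min\{n-2,\alpha+pq(\sigma-\alpha)\}$. By \eqref{exps}, finitely many steps lead to $u^q=O(|x|^{-n-\delta})$ with $\delta>0$. Now $u$ and $v$ differ from the Newtonian potentials of $v^p1_{\cE}$ and $u^q1_{\cE}$ by harmonic functions vanishing at infinity. It follows that $|x|^{n-2}v$ has a limit, which is positive by \eqref{low}. Inserting this into the potential for $u$, and using \eqref{low} for $u$ when $p>\frac n{n-2}$, we see that $u/\omega$ has a positive limit.
\end{proof}

We shall use the following form of the doubling argument of \cite{PQS}, and refer to it as \emph{point selection}. Let $(u_j,v_j)$ be positive solutions near closed balls, let $d_j$ be the distance to the boundary of the $j$-th ball, and fix $\vartheta>0$. Let $x_j$ maximize $d_j^\vartheta M_j$, and put $\ell_j:=1/M_j(x_j)$ and $L_j:=d_j(x_j)/\ell_j$. The pairs
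\[
\big(\ell_j^\alpha u_j(x_j+\ell_jx),\ \ell_j^\beta v_j(x_j+\ell_jx)\big)
\]
satisfy $M(0)=1$ and $M\leq2^\vartheta$ in $B_{L_j/2}$. If $L_j\to\infty$, then a subsequence converges in $C^2_{loc}$ to a bounded entire solution, and both of its components are positive by the strong maximum principle.

\subsection{The tail of a bubble in the critical case}

In this subsection $\kappa=0$, and $(\cU,\cV)$ is a bubble centred at $0$. Fast decay and \eqref{exps} show that $r^\alpha\cU(r)\to0$ and $r^\beta\cV(r)\to0$ as $r\to\infty$. They also give, as $R\to\infty$,
\begin{equation}\label{tail}
\frac{\cU(Rx)}{\cU(R)}\to|x|^{-\mu},\quad\frac{\cV(Rx)}{\cV(R)}\to|x|^{2-n},\quad
\frac{R^2\cV(R)^p}{\cU(R)}\to\theta,\quad\frac{R^2\cU(R)^q}{\cV(R)}\to0,
\end{equation}
where $\theta:=\mu(n-2-\mu)$. We write $(u_j,v_j)\sim(\cU,\cV)$ on sets $E_j$ if $u_j/\cU\to1$ and $v_j/\cV\to1$ uniformly on $E_j$.

\begin{lem}\label{neck}
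Let $\rho_j\to\infty$, $R_j/\rho_j\to\infty$ and $A_j:=\{\rho_j\leq|x|\leq R_j\}$. Let $D$ be $\R^n\setminus\{0\}$, or $\R^n\setminus\{0,z\}$ with $|z|>1$. Let $(u_j,v_j)$ be positive solutions whose domains contain $A_j$ and, for each compact $K\subset D$, contain $R_jK$ for large $j$. Suppose that
\begin{enumerate}
\item[(a)] $(u_j,v_j)\sim(\cU,\cV)$ on $\{|x|=\rho_j\}$;
\item[(b)] $u_j\leq2\cU$ and $v_j\leq2\cV$ in $A_j$;
\item[(c)] the Pohozaev integral of $(u_j,v_j)$ vanishes for $\rho_j\leq r\leq R_j$.
\end{enumerate}
Let $O\Subset D$ be an open set such that $M_j$ is bounded on $R_jO$ uniformly for large $j$. Then $(u_j,v_j)\sim(\cU,\cV)$ on $R_jK$ for every compact $K\subset O$.
\end{lem}

\begin{proof}
It suffices to prove the conclusion along a subsequence of any given subsequence.

\emph{Step 1. Estimates in $A_j$.} We have $|\Delta(v_j-\cV)|\leq C\cU^q$ in $A_j$. By Newton's theorem, the potential of $\cU^q1_{\{|x|>\rho_j\}}$ is at most $\Gamma(x)\int_{|y|>\rho_j}\cU^q=o(1)|x|^{2-n}$. The maximum principle, (a) and (b) therefore give
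\begin{equation}\label{vest}
|v_j-\cV|\leq o(1)\cV+\cV(R_j)\quad\text{in }A_j .
\end{equation}
Since $|t^p-1|\leq C|t-1|$ for $0\leq t\leq2$, it follows that
\[
|\Delta(u_j-\cU)|\leq o(1)\cV^p+C(|x|/R_j)^{n-2}\cV^p\quad\text{in }A_j.
\]
The potential of $(|x|/R_j)^{n-2}\cV^p1_{B_{R_j}}$ is largest at $0$, where it equals $\Gamma(R_j)\int_{B_{R_j}}\cV^p\leq\cU(R_j)$. Hence
\begin{equation}\label{uest}
|u_j-\cU|\leq o(1)\cU+C\cU(R_j)\quad\text{in }A_j .
\end{equation}

\emph{Step 2. The limit and its regular part.} The functions $\tilde u_j(x):=u_j(R_jx)/\cU(R_j)$ and $\tilde v_j(x):=v_j(R_jx)/\cV(R_j)$ are positive and superharmonic. By (b) and \eqref{tail}, along a subsequence they converge in $L^1_{loc}(D)$ and in $C^1_{loc}(B_1\setminus\{0\})$ to nonnegative superharmonic functions $\tilde u,\tilde v$. Fatou's lemma gives $-\Delta\tilde u\geq\theta\tilde v^p$ in $D$. In $B_1\setminus\{0\}$ equality holds and $\Delta\tilde v=0$. Write
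\[
\tilde u=|x|^{-\mu}+h_1,\qquad\tilde v=|x|^{2-n}+h_2 .
\]
By \eqref{vest} and \eqref{uest}, $h_1$ and $h_2$ are bounded near $0$.

The function $h_2$ is superharmonic in $D$ and bounded below near $0$ and $z$. So it extends to a superharmonic function on $\R^n$, harmonic in $B_1$. Its lower limit at infinity is nonnegative, and therefore $h_2\geq0$. Consequently
\begin{equation}\label{h1}
-\Delta h_1\geq\theta\big(\tilde v^p-|x|^{(2-n)p}\big)\geq0\quad\text{in }D,
\end{equation}
and the same reasoning shows that $h_1$ is nonnegative and superharmonic in $\R^n$.

Near $0$ we have $|\Delta h_1|\leq C\theta|x|^{-(n-2)(p-1)}$, and $(n-2)(p-1)<2$ whenever $\theta>0$. Hence $h_1$ is continuous at $0$, and $|x||\nabla h_1|\to0$ there.

\emph{Step 3. The regular part vanishes.} Divide (c) by $R_j^{n-2}\cU(R_j)\cV(R_j)$ and pass to the limit. For $0<r<1$ we obtain
\begin{equation}\label{limP}
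\int_{\partial B_r}\Big[r\big(2\tilde u_r\tilde v_r-\nabla\tilde u\cdot\nabla\tilde v\big)+\alpha\tilde u\tilde v_r+\beta\tilde v\tilde u_r+\frac{\theta r}{p+1}\tilde v^{p+1}\Big]=0 .
\end{equation}
The same identity holds for $(|x|^{-\mu},|x|^{2-n})$, which is the limit of the bubble itself. As $r\to0$, the difference of the two integrands is
\[
-\alpha(n-2)h_1(0)r^{1-n}-\beta\mu h_2(0)r^{-\mu-1}+\theta\,O(r^{-\mu-1})+o(r^{1-n}).
\]
If $\mu=n-2$, then $\theta=0$ and we get $h_1(0)=h_2(0)=0$. The strong minimum principle gives $h_1\equiv h_2\equiv0$. If $\mu<n-2$, we get $h_1(0)=0$, so $h_1\equiv0$. In this case $\theta>0$, and \eqref{h1} forces $h_2\equiv0$.

\emph{Step 4. Uniform convergence.} The nonnegative measures $-\Delta\tilde v_j$ now tend to zero on compact subsets of $D$. Since $R_j^{n-2}\cV(R_j)$ is bounded, this means that
\begin{equation}\label{nomass}
\int_{R_jK}u_j^q\to0\quad\text{for every compact }K\subset D .
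\end{equation}
Suppose that $R_jM_j(R_j\,\cdot)$ is unbounded on a compact subset of $O$. Apply point selection with $\vartheta=1$ in balls of radius $cR_j$ contained in $R_jO$. Along a subsequence we obtain balls $B_{\ell_j}(x_j)\subset R_jO$ with
\[
\int_{B_{\ell_j}(x_j)}u_j^q\geq c\,\ell_j^{\,n-q\alpha}=c\,\ell_j^\alpha .
\]
The bound on $M_j$ gives $\ell_j\geq c$, which contradicts \eqref{nomass}. Lemma \ref{grad} therefore shows that $\nabla\log\tilde u_j$ and $\nabla\log\tilde v_j$ are locally bounded in $O$. So the convergence in Step 2 is locally uniform in $O$, and \eqref{tail} completes the proof.
\end{proof}

\begin{lem}\label{ball}
Let $(u_j,v_j)$ be positive solutions in $B_{L_j}$, $L_j\to\infty$, which satisfy $M_j\leq C$ and converge locally uniformly to $(\cU,\cV)$. Then there is $\delta>0$ such that $u_j\leq2\cU$ and $v_j\leq2\cV$ in $\overline{B_{\delta L_j}}$ for large $j$.
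\end{lem}

\begin{proof}
Otherwise, along a subsequence, the first radius $R_j$ at which $\max\{u_j/\cU,v_j/\cV\}$ reaches $2$ satisfies $R_j\to\infty$ and $R_j/L_j\to0$. Condition (a) holds if $\rho_j\to\infty$ slowly enough, and (c) follows from \eqref{div}. Lemma \ref{neck} gives $(u_j,v_j)\sim(\cU,\cV)$ on $\{|x|=R_j\}$, a contradiction.
\end{proof}

\begin{lem}\label{supinf}
Every positive solution in $B_{3R}$ satisfies $(\sup_{B_R}M)^\alpha\inf_{B_{2R}}v\leq C(n,p,q)R^{2-n}$.
\end{lem}

\begin{proof}
By scaling take $R=1$. Suppose that the left side tends to infinity along a sequence $(u_j,v_j)$, and let $\iota_j:=\inf_{B_2}v_j$. Point selection in $\overline{B_2}$ with $\vartheta=(n-2)/\alpha$ gives
\[
L_j^{n-2}\ell_j^\beta\iota_j=d_j(x_j)^{n-2}M_j(x_j)^\alpha\iota_j\to\infty .
\]
Since $\ell_j^\beta\iota_j\leq1$, we have $L_j\to\infty$. By Theorem A, the rescaled solutions converge to a bubble along a subsequence. Apply Lemma \ref{ball} in the ball of radius $L_j/3$ about its centre. It gives $\ell_j^\beta\iota_j\leq CL_j^{2-n}$, a contradiction.
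\end{proof}

The next lemma follows a tail which surrounds the origin.

\begin{lem}\label{outer}
Let $(u,v)$ be a solution on $\cE$ with $P=0$, and let $(u_j,v_j):=(u_{\lambda_j},v_{\lambda_j})$ for some $\lambda_j>0$. Suppose there are $\rho_j,k_j\to\infty$ such that the annuli $\{\rho_j\leq|x|\leq k_j\rho_j\}$ lie in $\lambda_j^{-1}\cE$ and $(u_j,v_j)\sim(\cU,\cV)$ on them. Suppose also that $M_j\leq C$ on $\lambda_j^{-1}\cE\cap\{|x|\geq\rho_j\}$. Then $\cE=\cE_\infty$ and $N(r)\to0$ as $r\to\infty$.
\end{lem}

\begin{proof}
For large $j$, let $R_j\in[k_j\rho_j,\infty]$ be the supremum of all $R$ such that $\{\rho_j\leq|x|\leq R\}$ lies in $\lambda_j^{-1}\cE$ and $u_j\leq2\cU$, $v_j\leq2\cV$ there. If $R_j=\infty$ for some $j$, the conclusion holds.

Suppose that all $R_j$ are finite. If $\cE=\cE_0$, then $\lambda_j\to0$, and \eqref{low} gives $c\lambda_j^\beta\leq2\cV(R_j)$. Hence $(\lambda_jR_j)^{n-2}\leq C\lambda_j^\alpha\to0$. For either end, then, the sets $(\lambda_jR_j)^{-1}\cE$ exhaust $\R^n\setminus\{0\}$, and $\max\{u_j/\cU,v_j/\cV\}$ takes the value $2$ on $\{|x|=R_j\}$. This contradicts Lemma \ref{neck}.
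\end{proof}

\subsection{Upper and lower bounds}

We return to the full range \eqref{H}.

\begin{thm}\label{bounds}
For every solution on $\cE$, either alternative {\rm(i)} of Theorem \ref{Thm1} holds, or
\begin{equation}\label{two}
c\leq|x|^\alpha u\leq C,\qquad c\leq|x|^\beta v\leq C\qquad\text{on }\cE .
\end{equation}
In both cases $M\leq C/|x|$ on $\cE$.
\end{thm}

\begin{proof}
\emph{Step 1. The upper bound.} Suppose that $|x|M$ is unbounded on $\cE$. In the subcritical case, point selection in balls $\overline{B_{|x|/2}(x)}$ produces a positive entire solution, contrary to Theorem A.

Now let $\kappa=0$, and put $k:=(n-2)/\alpha>1$. Lemma \ref{supinf} and \eqref{low} give $M\leq C|x|^{-k}$ on $\cE_0$ and $M\leq C$ on $\cE_\infty$. Let
\[
\Lambda(r):=\sup\{M(x):x\in\cE,\ |x|\geq r\},
\]
and choose $s_j$ with $s_j\Lambda(s_j)\to\infty$. Let $r_j$ be the first of the numbers $r=s_j,s_j/2,s_j/4,\dots$ for which $\Lambda(r/2)\leq2^{k+1}\Lambda(r)$. It exists by the bounds just obtained, and $r_j\Lambda(r_j)\geq s_j\Lambda(s_j)$. Pick $x_j\in\cE$ with $|x_j|\geq r_j$ and $M(x_j)\geq\Lambda(r_j)/2$. Then $|x_j|M(x_j)\to\infty$, so $x_j$ tends to the end, and
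\begin{equation}\label{top}
M\leq CM(x_j)\quad\text{on }\cE\cap\{|x|\geq|x_j|/2\}.
\end{equation}

Put $\lambda_j:=1/M(x_j)$ and $(u_j,v_j):=(u_{\lambda_j},v_{\lambda_j})$. By \eqref{top} and Theorem A, along a subsequence there are points $y_j=x_j/\lambda_j+O(1)$ such that $(u_j,v_j)(y_j+\cdot)$ converges to a bubble $(\cU,\cV)$ centred at $0$. Let $L_j:=|y_j|$, so that $L_j\to\infty$. By Lemma \ref{ball}, the translated solutions are bounded by $(2\cU,2\cV)$ in $\overline{B_{\delta L_j}}$ for some $\delta\in(0,\frac13)$.

We apply Lemma \ref{neck} to the translated solutions, with $R_j=\delta L_j$ and with $z$ a limit point of $-y_j/R_j$. The hypothesis on the domains holds because $x_j$ tends to the end. In view of \eqref{top}, the lemma gives, for every fixed $T>2$,
\begin{equation}\label{around}
\frac{u_j(x)}{\cU(x-y_j)}\to1,\quad\frac{v_j(x)}{\cV(x-y_j)}\to1\qquad\text{uniformly for }2L_j\leq|x|\leq TL_j .
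\end{equation}
These annuli are centred at the origin, and $|x|M_j\to0$ on them. Since $P$ is constant and invariant under dilations, \eqref{Pbound} shows that $P=0$.

Let $k_j\to\infty$ so slowly that \eqref{around} holds with $T=k_j^2$ and the corresponding annuli lie in $\lambda_j^{-1}\cE$. With $\rho_j:=k_jL_j$, we have $(u_j,v_j)\sim(\cU,\cV)$ on $\{\rho_j\leq|x|\leq k_j\rho_j\}$, by \eqref{tail}. Lemma \ref{outer} and \eqref{top} now give $N\to0$ at the end, a contradiction. Thus $M\leq C/|x|$.

\emph{Step 2. The lower bound.} By Step 1 and Lemma \ref{grad}, near the end we have $|\nabla\log u|+|\nabla\log v|\leq C/|x|$, $|x|^2v^p\leq Cu$ and $|x|^2u^q\leq Cv$. Hence $\log N$ is a Lipschitz function of $\log r$, and \eqref{two} holds if $\liminf N>0$ at the end. If $N\to0$, then Lemma \ref{small} applies after a dilation.

It remains to exclude the case $\liminf N=0<\limsup N$. Fix $0<\varepsilon<\min\{\varepsilon_0,\limsup N\}$, and let $r_j$ tend to the end with $N(r_j)\to0$. Let $\lambda_j$ be the smallest radius larger than $r_j$ with $N(\lambda_j)=\varepsilon$. Then $\lambda_j$ tends to the end and $\lambda_j/r_j\to\infty$. A subsequence of $(u_{\lambda_j},v_{\lambda_j})$ converges to a positive solution in $\R^n\setminus\{0\}$ with $|x|M\leq\varepsilon$ on $\cE_0$. By Lemma \ref{small} the limit is a bounded entire solution. In the subcritical case this contradicts Theorem A.

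In the critical case the limit is a bubble, and $P=0$ by \eqref{Pbound}. Let $(\cU,\cV)$ be its translate centred at $0$. The hypotheses of Lemma \ref{outer} hold if $\rho_j,k_j\to\infty$ slowly enough. Hence $N\to0$ at the end, which is again a contradiction.
\end{proof}

\subsection{Radial symmetry}

\begin{thm}\label{sym}
Let $(u,v)$ be a positive solution in $\R^n\setminus\{0\}$ with $M\leq C/|x|$, and suppose that $u$ and $v$ are unbounded. Then $u$ and $v$ are radial and nonincreasing.
\end{thm}

\begin{proof}
Put $f:=u^q\leq C|x|^{-\beta-2}$ and $g:=v^p\leq C|x|^{-\alpha-2}$. The function $u-\Gamma*g$ is harmonic in $\R^n\setminus\{0\}$ and is $O(|x|^{-\alpha})$ with $0<\alpha<n-2$. So it vanishes. Arguing likewise for $v$, we get
\begin{equation}\label{rep}
u=\Gamma*g,\qquad v=\Gamma*f .
\end{equation}

Write $x=(s,y)\in\R\times\R^{n-1}$, and fix $\tau>0$. For $y\neq0$ and $0<t<f(x)$, let $I(x,t)$ be the component of $\{s':f(s',y)>t\}$ which contains $s$. It is a bounded interval, and its endpoints are semicontinuous functions of $(x,t)$. Define
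\[
f_+(x):=\big|\{t\in(0,f(x)):\text{the midpoint of }I(x,t)\text{ exceeds }\tau\}\big|,\qquad f_-:=f-f_+,
\]
and define $g_\pm$ in the same way. If the midpoint of $I(x,t)$ exceeds $\tau$, then so does its right endpoint, at which $f=t$. Hence $t\leq C\tau^{-\beta-2}$. Therefore
\begin{equation}\label{fplus}
f_+\leq C_\tau(1+|x|)^{-\beta-2},\qquad g_+\leq C_\tau(1+|x|)^{-\alpha-2}.
\end{equation}

Consider the antisymmetric form
\[
F(\phi,\psi):=\iint\phi(x)\,\partial_1\Gamma(x-x')\,\psi(x')\,dx\,dx' .
\]
We have $|\nabla\Gamma|*g\leq C|x|^{-\alpha-1}$ and $|\nabla\Gamma|*f\leq C|x|^{-\beta-1}$. Since $\alpha+\beta+3>n$, \eqref{fplus} shows that $F(f_+,g)$ and $F(g_+,f)$ converge absolutely. This justifies the uses of Fubini's theorem below.

The function $u(\cdot,y)$ takes the same value at both ends of each $I(x,t)$. Integrating first over these intervals, we find $F(f_+,g)=\int f_+\partial_1u=0$. Similarly $F(g_+,f)=0$. Adding, and using $F(f_+,g_+)+F(g_+,f_+)=0$, we obtain
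\begin{equation}\label{force}
F(f_+,g_-)+F(g_+,f_-)=0 .
\end{equation}

Let $I=(s_1,s_2)$ and $I'$ be bounded intervals, the midpoint of $I$ being larger than that of $I'$, and let $y\neq y'$. The function $w(s):=\int_{I'}\Gamma(s-s',y-y')\,ds'$ is a strictly decreasing function of the distance from $s$ to the midpoint of $I'$. Hence
\[
\int_I\int_{I'}\partial_1\Gamma(s-s',y-y')\,ds'\,ds=w(s_2)-w(s_1)<0 .
\]
Both terms in \eqref{force} are superpositions of such integrals. Moreover $f_-$ and $g_-$ are positive on sets of positive measure, because $f,g$ are unbounded and $f_+,g_+$ are bounded. It follows that $f_+=g_+=0$ almost everywhere.

Let $\tau\downarrow0$, and repeat the argument in the opposite direction. For almost all $(y,t)$, every component of $\{f(\cdot,y)>t\}$ then has midpoint $0$, so there is at most one component. The same is true for $g$. Thus $f$ and $g$ are even in $s$ and nonincreasing in $|s|$. The direction of the $s$-axis was arbitrary, and the theorem follows.
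\end{proof}

\subsection{Radial solutions}

Let $\cS$ be the set of solutions in $\R^n\setminus\{0\}$ which satisfy the inequalities \eqref{two} on all of $\R^n\setminus\{0\}$, for some $c,C>0$. By Theorem \ref{sym} they are radial. With $t=\log r$, the functions $U:=r^\alpha u$ and $V:=r^\beta v$ solve
\begin{equation}\label{ode}
\ddot U+c_1\dot U-aU+V^p=0,\qquad\ddot V+c_2\dot V-bV+U^q=0,
\end{equation}
where $c_1:=n-2-2\alpha$ and $c_2:=n-2-2\beta$. The only positive equilibrium is $(U_*,V_*)$. For a solution in $\cS$, the closure of the orbit of $(U,\dot U,V,\dot V)$ is compact and consists of orbits of solutions in $\cS$. Put
\[
Q(U,V):=\frac{U^{q+1}}{q+1}+\frac{V^{p+1}}{p+1}-aUV,\qquad H:=\dot U\dot V+Q(U,V).
\]
Since $c_1+c_2=-2\kappa$ and $b-a=\kappa(\alpha-\beta)$, we have
\begin{equation}\label{Hdot}
\dot H=2\kappa\,\dot U\,W,\qquad W:=\dot V+\tfrac{\alpha-\beta}2V .
\end{equation}
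If $\kappa=0$, then $a=b$, $c_1=-c_2$ and $P=|\mathbb S^{n-1}|H$.

\begin{lem}\label{order}
Let $k_1,k_2$ be positive continuous functions on $(0,\infty)$. Let $(\Phi,\Psi)\not\equiv0$ be a radial solution of $-\Delta\Phi=k_1\Psi$, $-\Delta\Psi=k_2\Phi$ in $\R^n\setminus\{0\}$, which is $o(r^{2-n})$ at $0$ and $o(1)$ at infinity. For every $r>0$ and $\gamma\in[0,n-2]$:
\begin{enumerate}
\item[(a)] if $\Phi(r)=0$ and $\Phi'(r)\geq0$, then $r\Psi'(r)+\gamma\Psi(r)>0$;
\item[(b)] if $\Phi(r)>0$ and $r\Phi'(r)+\gamma\Phi(r)=0$, then $\Psi(r)>0$.
\end{enumerate}
In particular, $\Phi$ and $\Phi'$ have no common zero.
\end{lem}

\begin{proof}
Consider a system $y_1''=\tilde k_1y_2$, $y_2''=\tilde k_2y_1$ on a half-line, with positive coefficients. If $y_1,y_1',y_2,y_2'$ are nonnegative and not all zero at one point, then $y_1$ grows at least linearly at $+\infty$.

The pair $(r^{n-2}\Phi,-r^{n-2}\Psi)$ solves such a system in the variable $r^{n-2}$, and $(\Phi,-\Psi)$ solves one in the variable $r^{2-n}$. Linear growth is excluded in both cases by the hypotheses. So neither of the following sets of inequalities holds at any $r$:
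\begin{gather}
\Phi\geq0,\quad r\Phi'+(n-2)\Phi\geq0,\quad\Psi\leq0,\quad r\Psi'+(n-2)\Psi\leq0;\label{fw}\\
\Phi\geq0,\quad\Phi'\leq0,\quad\Psi\leq0,\quad\Psi'\geq0.\label{bw}
\end{gather}
The same is true for $-(\Phi,\Psi)$.

In (a), if $\Psi\leq0$, the failure of \eqref{fw} gives $r\Psi'+(n-2)\Psi>0$. If $\Psi\geq0$, the failure of \eqref{bw} for $-(\Phi,\Psi)$ gives $\Psi'>0$. Either way the conclusion follows. In (b), $\Psi\leq0$ would imply \eqref{fw} or \eqref{bw}, depending on the sign of $\Psi'$. The last assertion follows by applying (a) to $\pm(\Phi,\Psi)$.
\end{proof}

The lemma applies to the difference of two distinct elements of $\cS$, and to $(r^{-\alpha}\dot U,r^{-\beta}\dot V)$ when $(U,V)$ is not constant. Thus \emph{the value of $(U,\dot U)$ at one time determines a solution in $\cS$}, and \emph{the zeros of $\dot U$ are simple} for nonconstant solutions.

\begin{thm}\label{radial}
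{\rm(i)} If $\kappa>0$, then $\cS=\{(u_*,v_*)\}$.

{\rm(ii)} If $\kappa=0$, then every element of $\cS$ is a Fowler solution with $P_*\leq P<0$, and $P$ determines it up to dilation.
\end{thm}

\begin{proof}
(i) Let $\mathcal A\subset\R^4$ be the closure of an orbit, and let $L>\max_{\mathcal A}|W|$. Define
\[
\chi_-(s):=\max\{W:U=s,\ \dot U\leq0\},\qquad\chi_+(s):=\min\{W:U=s,\ \dot U\geq0\}.
\]
The extrema are taken over $\mathcal A$, and are replaced by $-L$ and $L$, respectively, when the set is empty. Both functions are bounded and semicontinuous. Put $\chi:=\frac12(\chi_-+\chi_+)$.

By Lemma \ref{order}(a) with $\gamma=\frac{\alpha+\beta}2$, among points of $\mathcal A$ with the same $U$, the quantity $W$ is strictly increasing in $\dot U$. Hence $W-\chi(U)$ has the sign of $\dot U$ wherever $\dot U\neq0$. By \eqref{Hdot}, the continuous function
\[
\mathcal H:=H-2\kappa\int_0^U\chi(s)\,ds
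\]
is nondecreasing along each orbit in $\mathcal A$, and is constant only if $\dot U\equiv0$. In that case \eqref{ode} shows that the orbit is the equilibrium. Both limit sets of the given orbit therefore consist of the equilibrium. So $\mathcal H$ has the same limit at $\pm\infty$ and is constant, and the orbit is the equilibrium.

(ii) \emph{Step 1. The energy is negative and determines $\inf U$.} Let $m:=\inf U$. At a point of the orbit closure where $V$ is least, \eqref{ode} gives $aV\geq U^q\geq m^q$. Hence $V\geq m^q/a$ everywhere. At a point of the closure where $U=m$, we have $\dot U=0$ and $\ddot U\geq0$. The value of $(U,V)$ at this point therefore lies in
\[
\mathcal R:=\{U>0,\ U^q\leq aV,\ V^p\leq aU\}\subset\{U\leq U_*\},
\]
and
\[
H=Q(U,V)\leq aUV\Big(\frac1{p+1}+\frac1{q+1}-1\Big)<0 .
\]

Let $(m_1,V_1)$ and $(m_2,V_2)$ be these points for two orbits, with $m_1<m_2$. Lemma \ref{order}(b) with $\gamma=\alpha$ gives $V_1<V_2$. The curve $s\mapsto(s,\max\{V_1,s^q/a\})$, $m_1\leq s\leq m_2$, followed by a vertical segment going up to $(m_2,V_2)$, lies in $\mathcal R$. In $\mathcal R$ we have $Q_U=U^q-aV\leq0$ and $Q_V=V^p-aU\leq0$, and both vanish only at $(U_*,V_*)$. So $Q$ decreases strictly along the curve and does not increase along the segment.

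Thus $H$ is a strictly decreasing function of $m\in(0,U_*]$. In particular $P\geq P_*$. The limit sets of an orbit have the same energy as the orbit itself, and therefore
\begin{equation}\label{liminf}
\liminf_{t\to-\infty}U=\liminf_{t\to+\infty}U=m .
\end{equation}

\emph{Step 2. Periodicity.} Suppose that the orbit is not periodic. Then the plane curve $t\mapsto(U,\dot U)$ is injective and avoids $(U_*,0)$. It consists of graphs over the $U$-axis, lying alternately above and below the axis.

Assume that $U$ has a local minimum, with value $n_1$. By \eqref{liminf} there are adjacent local maxima before and after it, with values $N_0\neq N_1$. Suppose that $N_1<N_0$. The decreasing arc which starts at $(N_1,0)$ lies between the previous decreasing arc and the axis. So it ends at a value $n_2>n_1$, or converges to such a value; in the latter case the limit is the equilibrium. The next increasing arc, if there is one, lies between the previous increasing arc and the axis, and so on. Hence $U\geq n_2>m$ for all large $t$, contrary to \eqref{liminf}. If $N_1>N_0$, the same argument applies backward in time.

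So $U$ has no local minimum, and $U\to m$ as $t\to\pm\infty$. The orbit then tends to the equilibrium in both directions, and $m=U_*$. By Step 1, $\xi:=\log(U/U_*)$ and $\eta:=\log(V/V_*)$ are nonnegative. From \eqref{ode} and $e^s\geq1+s$ we get
\[
\ddot\xi+c_1\dot\xi\leq a(\xi-p\eta),\qquad\ddot\eta+c_2\dot\eta\leq a(\eta-q\xi).
\]
Multiply these by $\beta$ and $\alpha$, add, and integrate over $\R$. By \eqref{exps} the result is $2a\int(\xi+\eta)\leq0$. So the orbit is constant, a contradiction.

Finally, a periodic orbit passes through a point with $(U,\dot U)=(m,0)$. Hence it is determined by $m$, and so by $P$.
\end{proof}

\begin{lem}\label{lin}
Let $\kappa=0$, and let $(u,v)\in\cS$ with $(U,V)$ nonconstant. Suppose that $\Phi=r^{-\alpha}\phi$ and $\Psi=r^{-\beta}\psi$ solve
\[
-\Delta\Phi=pv^{p-1}\Psi,\qquad-\Delta\Psi=qu^{q-1}\Phi\qquad\text{in }\R^n\setminus\{0\},
\]
and that $|\phi|+|\psi|\leq C(1+|t|)$. Suppose also that the spherical means $\bar\phi,\bar\psi$ satisfy
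\begin{equation}\label{dH}
\dot V\dot{\bar\phi}+\dot U\dot{\bar\psi}+Q_U\bar\phi+Q_V\bar\psi=0 .
\end{equation}
Then $(\phi,\psi)$ is a multiple of $(\dot U,\dot V)$.
\end{lem}

\begin{proof}
At a minimum point of $U$ we have $\dot U=0$, $Q_V=-\ddot U<0$ and $Q_U\leq0$. The pair $(\dot U,\dot V)$ satisfies the hypotheses, and after subtracting a multiple of it we may assume that $\dot{\bar\phi}=0$ at this point. If $\bar\phi\neq0$ there, then $\bar\psi$ has the same strict sign, by Lemma \ref{order}(b) with $\gamma=\alpha$. This contradicts \eqref{dH}. So $\bar\phi=\dot{\bar\phi}=0$ at this point, and $(\bar\phi,\bar\psi)\equiv0$ by Lemma \ref{order}.

Next let $\Phi_1(r),\Psi_1(r)$ be the coefficients of $\Phi,\Psi$ along a nonconstant spherical harmonic, whose eigenvalue is at least $n-1$. Put $\mathcal L:=-\Delta+(n-1)r^{-2}$, $k_1:=pv^{p-1}$ and $k_2:=qu^{q-1}$. The functions $\Phi_0:=-u'$ and $\Psi_0:=-v'$ satisfy $\mathcal L\Phi_0=k_1\Psi_0$ and $\mathcal L\Psi_0=k_2\Phi_0$. By \eqref{rep} they are comparable to $r^{-\alpha-1}$ and $r^{-\beta-1}$.

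For $\varepsilon>0$, the functions $\hat\Phi:=(|\Phi_1|-\varepsilon\Phi_0)^+$ and $\hat\Psi:=(|\Psi_1|-\varepsilon\Psi_0)^+$ vanish near $0$. By Kato's inequality,
\[
\nu_1:=k_1\hat\Psi-\mathcal L\hat\Phi,\qquad\nu_2:=k_2\hat\Phi-\mathcal L\hat\Psi
\]
are nonnegative measures. Let $\zeta_R$ be a standard cutoff function for $B_R$. Integrating by parts, we find that only the terms containing derivatives of $\zeta_R$ survive, and
\[
\int\zeta_R\Psi_0\,d\nu_1+\int\zeta_R\Phi_0\,d\nu_2=O(R^{n-3-\alpha-\beta}\log R)=O(R^{-1}\log R).
\]
Hence $\nu_1=\nu_2=0$. Uniqueness for linear ordinary differential equations gives $\hat\Phi=\hat\Psi=0$. Letting $\varepsilon\to0$, we conclude that $\Phi_1=\Psi_1=0$.
\end{proof}

\subsection{Convergence}

Let $(u,v)$ be a solution on $\cE$. If $\kappa=0$ and alternative (i) holds, then $N\to0$ at the end, and $P=0$ by \eqref{Pbound}. If (i) fails, then \eqref{two} holds. As $\lambda$ tends to the end, the family $(u_\lambda,v_\lambda)$ is then precompact in $C^2_{loc}(\R^n\setminus\{0\})$, and its limit points belong to $\cS$. For $\kappa>0$, Theorem \ref{radial}(i) gives alternative (ii).

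Let $\kappa=0$. All limit points have the same Pohozaev integral as $(u,v)$. By Theorem \ref{radial}(ii), $P<0$ and the limit points are dilates of a single Fowler solution. If this is $(u_*,v_*)$, we are done. Otherwise let $Z=(U,V)$ be its profile, with least period $T_0$. We must show that the phase converges. We treat $t\to+\infty$; the case $t\to-\infty$ is identical.

Regard $w:=(r^\alpha u,r^\beta v)$ as a function on a half of the cylinder $\R\times\mathbb S^{n-1}$. Define
\[
d(t):=\min_{\tau\in\R/T_0\mathbb Z}\|w-Z(\cdot+\tau)\|_{L^2([t,t+1]\times\mathbb S^{n-1})},
\]
and let $\tau(t)$ be a minimizer. We know that $d(t)\to0$. On every interval of length $\frac12$, the map $\tau\mapsto Z(\cdot+\tau)$ embeds the circle $\R/T_0\mathbb Z$ in $L^2$, with uniform bi-Lipschitz constants. Hence
\begin{equation}\label{phase}
\operatorname{dist}(\tau(t),\tau(t'))\leq C\big(d(t)+d(t')\big)\quad\text{if }|t-t'|\leq\tfrac12 .
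\end{equation}
We claim that there is $T>0$ such that, for all large $t$,
\begin{equation}\label{half}
d(t)\leq\tfrac12\sup_{|s-t|\leq T}d(s).
\end{equation}

If not, there are $T_j\to\infty$ and $t_j\geq2T_j$ with $\sup_{|s-t_j|\leq T_j}d(s)<2d(t_j)$. Consider
\[
\xi_j:=\frac{w(t_j+\cdot)-Z(t_j+\tau(t_j)+\cdot)}{d(t_j)} .
\]
By \eqref{phase}, the $L^2$ norm of $\xi_j$ over $[s,s+1]\times\mathbb S^{n-1}$ is at most $C(1+|s|)$ for $|s|\leq T_j$. By elliptic estimates, a subsequence converges in $C^1_{loc}$ to a solution $\xi$ of the system linearized at a translate of $Z$, which we again call $Z$. The limit grows at most linearly. In $L^2([0,1]\times\mathbb S^{n-1})$ it has norm one, and it is orthogonal to $\dot Z$ by the minimality of $\tau(t_j)$.

For $w=(w_1,w_2)$, the Pohozaev integral takes the form
\[
P=\int_{\mathbb S^{n-1}}\big(\partial_tw_1\,\partial_tw_2-\nabla_{\mathbb S}w_1\cdot\nabla_{\mathbb S}w_2+Q(w_1,w_2)\big).
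\]
It has the same value for $w$ and for $Z$. Subtracting, dividing by $d(t_j)$ and passing to the limit, we see that $\xi$ satisfies \eqref{dH}. By Lemma \ref{lin}, $\xi$ is a multiple of $\dot Z$, a contradiction.

It follows from \eqref{half} that $d(t)\leq Ce^{-\delta t}$ for some $\delta>0$. By \eqref{phase}, $\tau(t)$ converges at the same rate to some $\tau_\infty$. Elliptic estimates then give $|w-Z(\cdot+\tau_\infty)|\leq Ce^{-\delta t}$. Theorem \ref{Thm1} is proved. \qed

\section{Proof of Theorem \ref{Thm2}}

Theorem \ref{bounds} applies at both ends. It gives $M\leq C/|x|$ in $\R^n\setminus\{0\}$, and \eqref{two} on $\cE_0$. By Theorem \ref{sym}, the solution is radial. It either has fast decay or belongs to $\cS$. In the subcritical case, Theorems \ref{Thm1} and \ref{radial} now give (i). In the critical case, Theorem \ref{Thm1} at the origin gives $P<0$, which excludes fast decay. By Theorem \ref{radial}, it only remains to show that the set $\mathcal I$ of values of $P$ on $\cS$ contains $(P_*,0)$.

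For $\kappa=0$, \eqref{ode} is a Hamiltonian system, with Lagrangian $\dot U\dot V+c_1U\dot V-Q(U,V)$. The characteristic equation at the equilibrium is
\[
(\sigma^2-a)^2-c_1^2\sigma^2=pq\,a^2 .
\]
Since $pq>1$, it has one pair of real and one pair of purely imaginary roots, all nonzero. Lyapunov's centre theorem provides nonconstant periodic orbits. By Theorem \ref{radial}(ii), their Pohozaev integrals lie in $(P_*,0)$.

At any nonconstant periodic orbit, Lemma \ref{lin} shows that $1$ is not an eigenvalue of the linearized Poincar\'e map within the energy level. Indeed, an eigenvector would give a linearized solution of at most linear growth which satisfies \eqref{dH} and is independent of $(\dot U,\dot V)$. By the implicit function theorem, $\mathcal I\cap(P_*,0)$ is open.

For $(u,v)\in\cS$, monotonicity and \eqref{rep} give $u\geq cr^2v^p$ and $v\geq cr^2u^q$ with $c=c(n)$. Hence $U$ and $V$ have a universal upper bound. By \eqref{Pbound} and Lemma \ref{grad}, they are also bounded below by a positive constant as long as $P$ stays away from $0$. So $\mathcal I$ is relatively closed in $(-\infty,0)$. By connectedness, $\mathcal I=[P_*,0)$. \qed

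\section{Proof of Theorem \ref{Thm3}}

By symmetry we may assume $p\leq q$.

\subsection{The subcritical and critical cases}

Let $\mathcal O$ be star-shaped with respect to $0$, and suppose that $(u,v)$ is a nonzero solution of \eqref{Dir}. By the strong maximum principle, $u,v>0$. If $pq\leq1$ or $\beta\geq n-2$, this is impossible by \cite{AS}. So \eqref{H} holds.

By boundary regularity, $u$ and $v$ are locally $W^{2,s}$ up to $\partial\Omega$ for every finite $s$. Let $\nu$ be the outer unit normal of $\mathcal O$. On $\partial\mathcal O$ we have $J\cdot\nu=(x\cdot\nu)\,\partial_\nu u\,\partial_\nu v$. Here $\partial_\nu u,\partial_\nu v>0$ by Hopf's lemma, while $x\cdot\nu\geq0$ and $\int_{\partial\mathcal O}x\cdot\nu=n|\mathcal O|$. Thus \eqref{div} gives
\[
P(r)\geq\int_{\partial\mathcal O}(x\cdot\nu)\,\partial_\nu u\,\partial_\nu v>0\qquad\text{for all large }r .
\]
If $\kappa>0$, then $P(r)\to0$ by Theorem \ref{bounds} and \eqref{Pbound}. If $\kappa=0$, then $P\leq0$ by Theorem \ref{Thm1}. Both cases are contradictory.

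\subsection{The supercritical case}

Let $\mathcal O=B_1$. On radial functions, the Green operator of $\Omega$ is
\[
Gg(r)=\int_1^\infty k(r,s)g(s)s^{n-1}ds,\qquad k(r,s)=\frac{1-\min\{r,s\}^{2-n}}{n-2}\,\max\{r,s\}^{2-n}.
\]
Supercriticality implies $pq>1$ and $(n-2)(p+1)>n$. It also gives
\[
\int_1^\infty\Big(\int_1^\infty k(r,s)^{p+1}s^{n-1}ds\Big)^{\frac{q+1}{p+1}}r^{n-1}dr\leq C\int_1^\infty r^{(q+1)(\frac n{p+1}+\frac n{q+1}-(n-2))-1}dr<\infty .
\]
Hence $G$ is a compact operator from radial $L^{(p+1)/p}(\Omega)$ to radial $L^{q+1}(\Omega)$. Its norm $S$ is attained at a unit vector $g\geq0$, and the Euler--Lagrange equation is $G((Gg)^q)=S^{q+1}g^{1/p}$.

Put $w_1:=Gg$ and $w_2:=G(w_1^q)$. These functions are positive, continuous up to the boundary, and zero on $\partial B_1$. They solve $-\Delta w_1=S^{-p(q+1)}w_2^p$ and $-\Delta w_2=w_1^q$, and so they are of class $C^2$. Since $pq\neq1$, suitable constant multiples of $w_1$ and $w_2$ solve \eqref{Dir}. \qed

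\end{document}
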